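\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\bC{\mathbf{C}}
\def\bT{\mathbf{T}}
\def\scrL{\mathscr{L}}
\def\cE{\mathcal{E}}
\def\cW{\mathcal{W}}
\def\cI{\mathcal{I}}
\def\eps{\varepsilon}
\def\grad{\nabla}
\def\rd{\mathrm{d}}
\newcommand{\Dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Area}{\operatorname{area}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Defects of optimal quantizers]{Quantization of measures and dislocations:\\ optimal configurations in the\\ $2$-dimensional periodic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the optimal quantizers of the uniform measure on a flat $2$-dimensional torus, for an arbitrary number $N$ of points. We show that: (1) the number of Voronoi cells that are not almost regular hexagons is bounded independently of $N$; (2) the second term in the expansion of the optimal error is given, to leading order, by a competition between strained lattices and a pair of dislocations. On the hexagonal torus the number of non-hexagonal cells was known to be $O(N^{1/4})$ and conjectured to be $O(\log N)$. On that torus we also find that, for almost all $N$, such cells do occur and the optimal error is
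$$
\frac{5}{18\sqrt3}\,\frac1N+\Big(\frac5{117\pi}+o(1)\Big)\frac{\log\log N}{N^2}.
$$
\end{abstract}

\maketitle

\section{Introduction}

To \emph{quantize} a probability measure is to replace it by a measure carried by $N$ points, chosen to make the Wasserstein distance between the two as small as possible. The problem comes from signal compression, and it reappears in numerical integration, clustering and optimal location \cite{GL}. It is also a basic model of crystallization: Gersho \cite{Ge} conjectured that, for large $N$, the cells of an optimal quantizer are essentially copies of a single polytope.

We work with the quadratic cost and the uniform measure on a flat torus $\bT=\bR^2/\Gamma$ of unit area. For a finite set $X\subset\bT$, let $\rd_X(y):=\Dist(y,X)$ and
$$
Q(X):=\int_\bT\rd_X(y)^2\,dy,\qquad Q_N:=\min_{\#X=N}Q(X).
$$
A minimizer is called an \emph{optimal quantizer}. The \emph{Voronoi cell} $V_x$ of $x\in X$ is the set where $\rd_X(y)=|y-x|$. Two facts are classical.
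\begin{enumerate}
\item By the moment theorem of L. Fejes T\'oth \cite{FT}, one has $Q_N\ge q/N$ and $NQ_N\to q$, where
$$
q:=\frac5{18\sqrt3}
$$
is the second moment of the regular hexagon of unit area.
\item By its stability versions \cite{GFT,Gr}, all but $o(N)$ cells of an optimal quantizer are almost regular hexagons.
\end{enumerate}
These facts leave room for grain boundaries, which involve about $\sqrt N$ cells, and for a growing number of point defects.

\subsection{The dynamical approach and the question of defects}

Caglioti, Golse and Iacobelli proposed to search for optimal quantizers by following the gradient flow of $Q$ \cite{CGI1,CGI2}. In the periodic $2$-dimensional case they computed the continuum energy of a slowly deformed hexagonal lattice, and they proved that its gradient flow removes small deformations. Local results for the body-centered cubic lattice have since been obtained in \cite{AI,LX}. All these multi-dimensional results assume that the configuration has the combinatorics of a perfect lattice.

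The simulations in \cite{CGI2} end in configurations with lines of non-hexagonal cells. The authors ask whether such lines belong to the minimizers, or are produced by the boundary or by the flow stopping at a local minimum. They also point out that the hexagonal tiling is not the minimizer for finite $N$. Indeed, most values of $N$ are incompatible with any tiling of $\bT$ by regular hexagons, and exact crystallization theorems such as those of \cite{Th,BPT} assume compatibility.

To our knowledge, the best result valid for all $N$ is due to Tisdell, Choksi and Lu \cite{TCL}. On the hexagonal torus they proved that an optimal quantizer has $O(N^{1/4})$ non-hexagonal cells. Guided by a conjecture on the gaps between the integers $a^2+ab+b^2$, they conjectured the bound $O(\log N)$.

\subsection{The periodic 2D case: main results}

Our first result holds on every flat torus, and its bound does not depend on $N$.

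\begin{thm}\label{T-Defects}
For each flat torus $\bT$ and each $\delta>0$ there is a constant $C$ with the following property. For every $N$ and every optimal quantizer $X$ with $N$ points, all but at most $C$ of the cells $V_x$ are hexagons such that $\sqrt N(V_x-x)$ is within Hausdorff distance $\delta$ of a regular hexagon of unit area centered at the origin.
\end{thm}

The proof of Theorem \ref{T-Defects} occupies sections \ref{S2} to \ref{S5}. In particular, with periodic boundary conditions, minimizers have no lines of defects.

Our second result concerns the remainder $R_N$, defined by
$$
Q_N=\frac qN+\frac{R_N}{N^2}.
$$
A lattice $L\supset\Gamma$ defines a configuration of $n(L):=[L:\Gamma]$ points on $\bT$. Let $G(L)\ge q$ be the second moment of its Voronoi cell, rescaled to unit area. Set
$$
S_N:=\min_{L\supset\Gamma}\Big\{n(L)\big(G(L)-q\big)+2\kappa\log\big(1+|N-n(L)|\big)\Big\},\qquad\kappa:=\frac5{117\pi}.
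$$
The first term is the elastic energy needed to fit the lattice on the torus. The second is the energy of a pair of dislocations which supplies, or removes, a row of $|N-n(L)|$ points.

\begin{thm}\label{T-Remainder}
On each flat torus,
$$
R_N=S_N+O\big(1+\sqrt{S_N}\big)\qquad\hbox{and}\qquad R_N\le\kappa\log N+O(1).
$$
\end{thm}

The quantity $S_N$ is purely arithmetic. It can be evaluated in the setting of \cite{CGI2,TCL}.

\begin{thm}\label{T-Hex}
Let $\Gamma$ be a hexagonal lattice. There is a set of integers $N$ of density one along which
$$
R_N\sim\frac5{117\pi}\log\log N
$$
and every optimal quantizer has a non-hexagonal cell.
\end{thm}

Theorems \ref{T-Remainder} and \ref{T-Hex} are proved in section \ref{S6}. By Theorem \ref{T-Hex}, the constant in Theorem \ref{T-Defects} cannot be taken to be zero, even for large $N$. Moreover, since $R_N$ is unbounded, Theorem \ref{T-Defects} cannot be obtained by charging a fixed amount of energy to each defect, as is done in stability arguments.

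We prove it instead by an induction on scales. The total Burgers vector of the defects, counted without cancellation between clusters, is an integer which can only increase when the clusters are resolved at a finer scale. Upper and lower bounds with the same constant $\kappa$ show that, after the first scale at which it is nonzero, it increases by a bounded amount only. Two operations make the comparison possible: we refill a disc with a standard configuration, and we restore the number of points at bounded cost by letting a distant dislocation climb.

Several tools are borrowed. The cell inequality of section \ref{S2} is a quantitative form of the one in \cite{FT}; compare \cite{GFT,BPT}. The elastic energy of the lattice is that of \cite{CGI2}, and we use the rigidity estimate of \cite{FJM}. The displacement and the Airy function of an edge dislocation are classical \cite{HL}. The growth and merging of discs comes from Ginzburg--Landau theory \cite{Je,Sa}. For logarithmic energy estimates in continuum models of dislocations see \cite{GLP,MSZ,Gi}. Theorem \ref{T-Defects} is an analogue of the bound on the number of vortex cores in \cite{BBH}, which rests on a Pohozaev identity that is not available here.

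The constant in Theorem \ref{T-Defects} is not explicit. Our results concern global minimizers in dimension $2$. They say nothing about local minima, nor about Gersho's conjecture in higher dimension.

\section{The contribution of a single Voronoi cell}\label{S2}

From now on $N$ is large and we dilate $\bT$ so that its area is $N$. Cells are considered in the periodic extension to $\bR^2=\bC$. The \emph{excess} of a finite set $X$ is
$$
\cE(X):=Q(X)-2qN+q\,\#X,\qquad\hbox{so that}\qquad R_N=\min_{\#X=N}\cE(X).
$$
Positive constants $C,c$ may depend on the shape of $\bT$ and on parameters fixed earlier, but never on $N$. We write $a\wedge b:=\operatorname{Im}(\bar ab)$.

\begin{lem}\label{L-Cover}
There is a constant $D\ge2$ such that $\rd_X\le D$ for every optimal quantizer.
\end{lem}

\begin{proof}
Comparison with a grid gives $Q(X)\le CN$. At least half of the points have another point within distance $C$, and one of these satisfies $\int_{V_x}(1+|y-x|^2)dy\le C$. Deleting it increases $Q$ by at most $C$. Reinserting it at a maximum point of $\rd_X$ decreases $Q$ by at least $c(\max\rd_X)^4$.
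\end{proof}

Fix a Delaunay triangulation of $X$, and let $k_x$ be the degree of $x$. The cell $V_x$ has at most $k_x$ sides. By Euler's formula there are $2\,\#X$ triangles, and $\sum_xk_x=6\,\#X$. Set
$$
\psi(\vartheta):=\frac{\tan\vartheta}{1+\frac13\tan^2\vartheta}=\frac{3\sin2\vartheta}{4+2\cos2\vartheta},\qquad\nu(k):=2k\,\psi(\pi/k).
$$
One has $\psi''<0$ on $(0,\pi/2)$, hence $\nu''<0$, and $\nu(6)=1/q$. A right triangle of area $a$, with an acute angle $\vartheta$ at $x$, satisfies
\begin{equation}\label{RightTri}
\int(|y-x|^2-2q)\,dy=\frac{(a-q\psi(\vartheta))^2}{\psi(\vartheta)}-q^2\psi(\vartheta).
\end{equation}
We recall from \cite{FT} that a convex polygon of area $a$ with at most $k$ sides has second moment at least $a^2/\nu(k)$ about any point, with equality only for the regular $k$-gon centered at that point.

With $\beta:=q^2\nu'(6)$, define
$$
\eps(x):=\int_{V_x}(|y-x|^2-2q)\,dy+q+\beta(k_x-6),\qquad\hbox{so that}\qquad\cE(X)=\sum_x\eps(x).
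$$
Let $\scrL$ be the hexagonal lattice of covolume one. Its six shortest vectors satisfy $|b|^2=2/\sqrt3$.

\begin{lem}\label{L-Cell}
One has $\eps(x)\ge c|k_x-6|$. There is $\eta_0>0$ such that, if $\eps(x)\le\eta_0$, then $k_x=6$, the cell $V_x$ is a hexagon, and for some rotation $O$ the neighbors of $x$ are within $C\sqrt{\eps(x)}$ of the points $x+Ob$, where $b$ runs over the shortest vectors of $\scrL$.
\end{lem}

\begin{proof}
With $k=k_x$, the inequality just recalled gives
$$
\eps(x)\ge\frac{(|V_x|-q\nu(k))^2}{\nu(k)}+q^2\big(\nu(6)+\nu'(6)(k-6)-\nu(k)\big).
$$
The first claim follows from the strict concavity of $\nu$. If $\eps(x)$ is small, then $k=6$, the area of $V_x$ is close to $1$, and its moment is almost minimal. By compactness, $V_x$ is close to a regular hexagon centered at $x$. Cut it into twelve right triangles with areas $a_j$ and angles $\vartheta_j$ at $x$. Since $\sum\vartheta_j=2\pi$, formula \eqref{RightTri} and $\psi''<0$ give
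$$
\eps(x)\ge c\sum_j\big(|a_j-\tfrac1{12}|^2+|\vartheta_j-\tfrac\pi6|^2\big).
$$
The neighbors of $x$ are its reflections in the sides of $V_x$, and the claim follows.
\end{proof}

Fix a small $\eta\le\min(\eta_0,1)$. Call $x$ \emph{good} if $\eps(x)\le\eta$, and let $Z$ be the set of the other, \emph{bad}, points. Theorem \ref{T-Defects} amounts to a bound on $\#Z$ for each small $\eta$.

We shall only consider configurations with $\rd_X\le D$. For these, we set
$$
\Omega:=\{y:\Dist(y,Z)>10D\},\qquad\mu:=\sum_x\frac{\eps(x)}{|V_x|}\mathbf 1_{V_x}\,dy,
$$
$$
g(t):=\mu\big(\{y:\Dist(y,Z)\le e^t\}\big).
$$
Thus $\mu(\bT)=\cE(X)$, and
\begin{equation}\label{Count}
\eta\,\#Z\le g(t)\qquad\hbox{whenever }e^t\ge D.
\end{equation}

\section{The energy of a hexagonal lattice with dislocations}\label{S3}

\subsection{Charts and Burgers vectors}

Triangulate $\scrL$ by equilateral triangles of area $\frac12$. The Delaunay triangles meeting $\Omega$ have good vertices. On a simply connected open subset of $\Omega$ we can lay them one after the other on the triangles of $\scrL$, preserving orientation, because all degrees equal six. We obtain a piecewise affine local homeomorphism $\Phi$, called a \emph{chart}. By Lemma \ref{L-Cell},
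\begin{equation}\label{Strain}
\Dist(\grad\Phi,SO(2))^2\le C\frac{d\mu}{dy}\le C\eta .
\end{equation}
Two charts differ by a map $z\mapsto e^{ij\pi/3}z+b$ with $j\in\bZ$ and $b\in\scrL$. Continuing a chart along a loop in $\Omega$ produces such a map, the \emph{holonomy} of the loop. If the holonomy is a translation, we call $b$ the \emph{Burgers vector}.

Let $\|b\|$ be the least number of shortest vectors of $\scrL$ with sum $b$. Then $\|b\|\le\frac{\sqrt3}2|b|^2$. The \emph{charge} of a disc with boundary in $\Omega$ is $\|b\|$ if the holonomy of its boundary is the translation by $b$, and $+\infty$ if it is not a translation. Charge is subadditive: if a disc $B$ contains disjoint discs $B_i$ covering $B\setminus\Omega$, then its charge is at most the sum of theirs.

For $t\le\bar t:=\frac12\log N-\log\log N$, we define
\begin{center}
$p(t):=$ the least total charge of a finite family of disjoint closed discs\\ of radii at most $e^t$ whose interiors cover $\bT\setminus\Omega$.
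\end{center}
The function $p$ is nonincreasing, with values in $\{0,1,2,\dots,+\infty\}$.

We use the following estimate \cite[Theorem 3.1]{FJM}. If $U$ is a bounded Lipschitz domain and $v\in H^1(U;\bR^2)$, there is $O\in SO(2)$ such that
\begin{equation}\label{Rigid}
\|\grad v-O\|_{L^2(U)}\le C(U)\|\Dist(\grad v,SO(2))\|_{L^2(U)},
\end{equation}
and $C(U)$ is invariant under similarities.

\begin{lem}\label{L-Annulus}
Let $1<\theta\le4$ and $A=\{r<|z|<\theta r\}\subset\Omega$. If $\mu(A)\le c_\theta r^2$, then the holonomy around $A$ is a translation by some $b$. Moreover, for some rotation $O$,
$$
\int_A|\grad\Phi-O|^2+|b|^2\le C_\theta\,\mu(A).
$$
\end{lem}

\begin{proof}
Apply \eqref{Strain} and \eqref{Rigid} to overlapping sectors, along two turns of the universal cover of $A$. This gives one rotation $O$ such that $\int|\grad\Phi-O|^2\le C_\theta\mu(A)$ on both turns. The gradients on the two turns differ by the factor $e^{ij\pi/3}$, which must therefore be $1$. Finally, $b=\oint(\grad\Phi-O)\,dz$ on each circle in $A$. Average over the radius and use the Cauchy--Schwarz inequality.
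\end{proof}

When using this lemma we rotate the coordinates so that $O=I$.

\subsection{The elastic energy}

For a Delaunay triangle $T$, and for an arbitrary oriented triangle $T$ respectively, set
$$
w(T):=\int_T(\rd_X^2-2q)\,dy+\frac q2,
$$
$$
\tilde w(T):=\int_T\Dist(y,\hbox{vertices of }T)^2dy-2q\Area^\pm(T)+\frac q2,
$$
where $\Area^\pm$ is the signed area. Then $\cE(X)=\sum_Tw(T)$. If $T$ meets $\Omega$, it is covered by the cells of its vertices, so that $w(T)=\tilde w(T)$.

Let $H^\circ$ denote the trace-free symmetric part of a matrix $H$. By \cite[Theorem 1.2]{CGI2}, after rescaling, the Voronoi cell of $(I+H)\scrL$ has second moment
\begin{equation}\label{CGI}
q\big(\det(I+H)^2+\tfrac35|H^\circ|^2\big)+O(|H|^3).
\end{equation}
This moment is twice the integral in $\tilde w((I+H)\triangle)$, where $\triangle$ is a triangle of $\scrL$. Hence
\begin{equation}\label{Quad}
2\tilde w((I+H)\triangle)=\cW(H)+O(|H|^3),\qquad\cW(H):=q\big((\Tr H)^2+\tfrac35|H^\circ|^2\big).
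\end{equation}
In particular $\tilde w((I+H)\triangle)\le C|H|^2$ for $H$ in any bounded set. For $T$ meeting $\Omega$ we can write $w(T)=|T|\,W(\grad\Phi)$, where $W(MO)=W(M)$ for $O\in SO(2)$, and $W(I+H)=\cW(H)+O(|H|^3)$. For small $\eta$, it follows that $0\le W(\grad\Phi)\le C\,d\mu/dy$.

The Legendre transform of $\cW$, on symmetric matrices, is
$$
\cW^*(\Sigma)=\frac{(\Tr\Sigma)^2}{16q}+\frac{5|\Sigma^\circ|^2}{12q}.
$$
For symmetric $\Sigma$, one has at each point of $\Omega$
\begin{equation}\label{Dual}
W(\grad\Phi)\ge\Sigma:(\grad\Phi-I)-\cW^*(\Sigma)-C|\Sigma||\grad\Phi-I|^2-C|\Sigma|^3 .
\end{equation}
Indeed, write $\grad\Phi=(I+S)O$ with $S$ symmetric and small. Then $S$ differs from the symmetric part of $\grad\Phi-I$ by $O(|\grad\Phi-I|^2)$. Since $W(I+S)\ge c|S|^2$, the quantity $\Sigma:S-W(I+S)$ is positive only if $|S|\le C|\Sigma|$. In that case it is at most $\cW^*(\Sigma)+C|\Sigma|^3$.

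The next lemma compares the energy of the cells with that of the triangles. We denote by $\chi(T)$ the value of $\chi$ at the barycenter of $T$.

\begin{lem}\label{L-Convert}
Let $\chi$ be a Lipschitz function which is locally constant outside a set whose $10D$-neighborhood $U$ is contained in $\Omega$. Then
$$
\Big|\int\chi\,d\mu-\sum_T\chi(T)w(T)\Big|\le C\Lip(\chi)\,|U|^{1/2}\mu(U)^{1/2}.
$$
\end{lem}

\begin{proof}
Let $\vartheta_{x,T}$ be the angle of $T$ at its vertex $x$, and set
$$
\eps(x,T):=\int_{V_x\cap T}(|y-x|^2-2q)\,dy+\mathbf 1_{x\in T}\Big(\frac q6+\Big(\beta-\frac q6\Big)\Big(1-\frac{3\vartheta_{x,T}}\pi\Big)\Big).
$$
Then $\sum_T\eps(x,T)=\eps(x)$ and $\sum_x\eps(x,T)=w(T)$. This quantity vanishes in the lattice $\scrL$, so that $|\eps(x,T)|\le C\sqrt{\eps(x)}$ for good $x$, by Lemma \ref{L-Cell}. If $\eps(x,T)\ne0$ and $\chi$ is not constant on $V_x\cup T$, then $x$ is good and $V_x\subset U$. The difference in the statement is therefore at most $C\Lip(\chi)\sum_{V_x\subset U}\sqrt{\eps(x)}$, and we conclude by the Cauchy--Schwarz inequality.
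\end{proof}

Thus, a cutoff across an annulus $A\subset\Omega$ of fixed ratio produces an error $O(\sqrt{\mu(A)})$.

\subsection{Sharp lower bounds}

Observe that $\kappa=\frac{3q}{13\pi}\cdot\frac2{\sqrt3}$.

\begin{lem}\label{L-Lower}
Let $A=\{r<|z|<r'\}\subset\Omega$, with $r$ large, $r'\ge4r$ and $\mu(A)\le\sqrt r$. Then the holonomy around $A$ is a translation by some $b$, and
$$
\mu(A)+C\sqrt{\mu(A)}\ge\kappa\|b\|\Big(\log\frac{r'}r-C\Big).
$$
\end{lem}

\begin{proof}
Apply Lemma \ref{L-Annulus} to overlapping annuli $A_j\subset A$ of ratio $4$ and radii $r_j\simeq2^jr$. It gives the first claim and $|b|\le Cr^{1/4}$. It also gives rotations $O_j$ with $|O_j-O_{j+1}|\le C\sqrt{\mu(A)}/r_j$. Normalizing the outermost rotation to be $I$, we get
$$
\int_{A_j}|\grad\Phi-I|^2\le C\mu(A)\qquad\hbox{for all }j.
$$
We may assume that $b\neq0$ and that $r'/r$ is large. Take orthonormal coordinates in which $b=(|b|,0)$. Let $\varphi$ be smooth, with $|\varphi'|+|\varphi''|\le C$, constant within distance $1$ of $\log r$ and of $\log r'$, and with $\varphi'=1$ on $[\log r+2,\log r'-2]$. Set
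$$
\phi:=-\alpha\,y_2\,\varphi(\log|y|),\qquad\Sigma:=\operatorname{cof}\grad^2\phi,\qquad\alpha:=\frac{6q|b|}{13\pi}.
$$
Let $u:=\Phi-\mathrm{id}$, which has period $b$. Then
$$
\Sigma:\grad u\,dy=du_1\wedge d(\partial_2\phi)-du_2\wedge d(\partial_1\phi).
$$
Near both boundary circles $\grad\phi=(0,-\alpha\varphi)$ is constant. Hence Stokes' formula gives
$$
\int_A\Sigma:\grad u=\alpha|b|\big(\varphi(\log r')-\varphi(\log r)\big)\ge\alpha|b|\Big(\log\frac{r'}r-C\Big).
$$
Where $\varphi'=1$ one has, in polar coordinates $(\rho,\vartheta)$,
$$
(\Tr\Sigma)^2=4\alpha^2\rho^{-2}\sin^2\vartheta,\qquad|\Sigma^\circ|^2=2\alpha^2\rho^{-2}\cos^2\vartheta .
$$
Therefore $\int_A\cW^*(\Sigma)\le\frac{13\pi}{12q}\alpha^2(\log\frac{r'}r+C)$. Since $|\Sigma|\le C|b|/\rho$, the last two terms of \eqref{Dual} have integral at most $C(|b|\mu(A)+|b|^3)/r\le C$. We conclude that
$$
\int_{\operatorname{supp}\Sigma}W(\grad\Phi)\ge\frac{3q}{13\pi}|b|^2\Big(\log\frac{r'}r-C\Big).
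$$
By Lemma \ref{L-Convert}, applied to a cutoff at each end of $A$, the left hand side is at most $\mu(A)+C\sqrt{\mu(A)}$. It remains to use $|b|^2\ge\frac2{\sqrt3}\|b\|$.
\end{proof}

\begin{cor}\label{C-Lower}
Assume that $Z$ is covered by $k$ discs of radius $e^s$ centered at points of $Z$, where $s$ is large, $s\le t\le\bar t$ and $g(t)\le e^{s/2}$. Then, for each $P>0$,
$$
g(t)+C\sqrt{g(t)}\ge\kappa\int_s^t\min(p(\tau),P)\,d\tau-C,\qquad C=C(k,P).
$$
\end{cor}

\begin{proof}
Remove from $[s+3,t]$ the intervals of length $6$ centered at the logarithms of the distances between the $k$ centers. At most $k^2$ intervals $[a,a']$ remain, and we discard those of length less than $2$.

For each remaining interval, every distance between centers is at most $e^{a-3}$ or at least $e^{a'+3}$. This splits the centers into classes, and we choose a representative $z_j$ in each class. The annuli $\{e^a<|z-z_j|<e^{a'}\}$ lie in $\Omega$ and within distance $e^t$ of $Z$. Their inner discs cover $\bT\setminus\Omega$, so their total charge is at least $p(a)$, and $p(a)\ge p(\tau)$ for $\tau\in[a,a']$.

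All these annuli, for all the intervals, are disjoint, and there are at most $k^3$ of them. Add up the inequalities of Lemma \ref{L-Lower}.
\end{proof}

\section{Construction of competitors}\label{S4}

A \emph{mesh} is a triangulated torus, together with a continuous map of degree one to $\bT$ which is affine on each triangle. Triangles may overlap or be reversed. If $Y$ is the image of the set of vertices, the \emph{cost} of a triangle $T$ is
$$
\int_T\rd_Y^2\,dy-2q\Area^\pm(T)+\frac q2\le\tilde w(T).
$$
A mesh with $n$ vertices has $2n$ triangles. They cover $\bT$, and their signed areas add up to $N$. Adding points does not increase $Q$. Hence
\begin{equation}\label{Mesh}
R_N\le\hbox{total cost}+q(N-n)\qquad\hbox{if }n\le N.
\end{equation}
The Delaunay mesh of $X$ has total cost $\cE(X)$. In the modifications below, each triangle that is kept also keeps its nearest points, so its cost does not increase. New triangles are estimated by $\tilde w$.

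\begin{lem}\label{L-Glue}
Fix $\theta>1$ and $K$, and let $A=\{r<|z|<\theta r\}$ with $r$ large. Let $X$ and $X^*$ have charts $\Phi$ and $\Phi^*$ on the universal cover of $A$, with the same Burgers vector. Assume that
$$
J:=\int_A\big(|\grad\Phi-I|^2+|\grad\Phi^*-I|^2+r^{-2}|\Phi-\Phi^*|^2\big)\le K.
$$
Then the mesh of $X$ outside $A$ and the mesh of $X^*$ inside $A$ can be joined by triangles in $A$ of total cost at most $C_{\theta,K}J$. In $A$ the new mesh is combinatorially a piece of $\scrL$. Its chart is $\Phi$ near the outer circle and $\Phi^*$ near the inner circle.
\end{lem}

\begin{proof}
The gradients are bounded, so $\grad\Phi-I$ and $\grad\Phi^*-I$ are bounded in $L^4(A)$. By Morrey's inequality, $|\Phi-\Phi^*|\le C\sqrt r$, and $\Phi-\mathrm{id}$ has oscillation at most $C\sqrt r$ on each half of $A$. Both charts are orientation preserving local homeomorphisms. By a degree argument, they are injective on such sectors, at distance more than $C\sqrt r$ from the boundary.

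Hence $h:=(\Phi^*)^{-1}\circ\Phi$ is defined and injective in the middle half of $A$. It is single valued because the Burgers vectors agree. It maps the triangles of $X$ onto those of $X^*$, and $|h(z)-z|\le C|\Phi(z)-\Phi^*(z)|$.

Identify the two triangulations there by means of $h$. Let $\chi$ be a radial cutoff with $|\grad\chi|\le C/r$, which passes from $1$ (inside) to $0$ (outside) in the middle third of $A$. Place the vertex $x$ at $x+\chi(x)(h(x)-x)$. The triangle corresponding to $T$ is then a translate of $(I+H)\triangle$, where
$$
|H|\le C\Big(\big|\grad\Phi|_T-I\big|+\big|\grad\Phi^*|_{h(T)}-I\big|+r^{-1}\max_T|\Phi-\Phi^*|\Big)\le C .
$$
Its cost is at most $C|H|^2$, and the sum of these bounds is at most $CJ$.
\end{proof}

We can now describe our three operations. For a disc $B$, we denote by $\theta B$ the concentric disc with radius multiplied by $\theta$.

\begin{prop}\label{P-Surgery}
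Fix $\theta\in(1,2]$ and $K$. Let $B$ be a disc of large radius $r$ such that $\theta B$ is embedded in $\bT$, the annulus $A:=\theta B\setminus B$ lies in $\Omega$, and $\mu(A)\le K$. Let $b$ be its Burgers vector. The Delaunay mesh can be modified in $\theta B$ in each of the following ways. The constant $C$ depends on $\theta$ and $K$, while $c_\theta$ depends on $\theta$ only.
\begin{enumerate}
\item[(a)] \emph{Filling.} The number of vertices changes by at most $Cr^2+\#(Z\cap B)$, and the cost increases by at most
$$
\kappa\|b\|\log r-\mu(B)+C\sqrt{\mu(A)}.
$$
\item[(b)] \emph{Climb.} Let $b\neq0$, and let $m$ be an integer with $|m|\le c_\theta r$. The number of vertices increases by an amount in $[m-C,m]$, and the cost increases by at most $C$. Only triangles in $A$ are deformed; the content of $B$ is translated.
\item[(c)] \emph{Dipole.} Let $\theta B\subset\Omega$, $\mu(\theta B)\le K$ and $|m|\le c_\theta r$. The number of vertices increases by an amount in $[m-C,m]$, and the cost increases by at most $2\kappa\log r+C$.
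\end{enumerate}
\end{prop}

\begin{proof}
Center $B$ at the origin. By Lemma \ref{L-Annulus}, we may assume that
$$
\int_A|\grad\Phi-I|^2+|b|^2\le C\mu(A).
$$

\smallskip
\noindent{\it Step 1: Standard dislocations.}

For a shortest vector $a$ of $\scrL$, let $\zeta:=a/(4\pi i)$ and
$$
u_a(z):=\tfrac1{13}\big(16\zeta\log z-10\zeta\log\bar z-10\bar\zeta z/\bar z\big).
$$
This function has period $a$ around the origin, and
$$
\operatorname{Re}\partial_zu_a=\tfrac6{13}\operatorname{Re}\frac\zeta z,\qquad\partial_{\bar z}u_a=\tfrac{10}{13}\Big(\frac{\bar\zeta z}{\bar z^2}-\frac\zeta{\bar z}\Big).
$$
Since $\cW(\grad u)=q\big(4(\operatorname{Re}\partial_zu)^2+\frac65|\partial_{\bar z}u|^2\big)$, we find
\begin{equation}\label{Kappa}
\int_{|z|=\rho}\cW(\grad u_a)\,|dz|=\frac{2\pi q}\rho\cdot\frac{24}{13}|\zeta|^2=\frac\kappa\rho.
\end{equation}

Take $k\le C$ shortest vectors $a_j$, and equally spaced points $z_j$ on the circle $|z|=r/2$. Set
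$$
\Psi(z):=z+\sum_{j=1}^ku_{a_j}(z-z_j)+\hbox{constant},
$$
$$
X^*:=\{z:\ \Psi(z)\in\scrL,\ |z-z_j|\ge r_0\hbox{ for all }j\},
$$
where $r_0$ is a large constant. The set $X^*$ is well defined because the periods of $\Psi$ lie in $\scrL$. At distance $\rho\ge2r_0$ from the $z_j$, it is locally a small deformation of $\scrL$. Its chart $\Phi^*$ is the piecewise affine interpolation of $\Psi$, and $\grad\Phi^*=\grad\Psi+O(\rho^{-2})$. The remaining Delaunay triangles are bounded in number and size. By \eqref{Quad} and \eqref{Kappa}, the triangles of $X^*$ in $2B$ cost at most
\begin{equation}\label{Standard}
\kappa k\log r+C.
\end{equation}
Here we used that $\rho^{-3}$ and $|z-z_i|^{-1}|z-z_j|^{-1}$, for $i\ne j$, have bounded integrals. If $k=0$, then $X^*$ is a translate of $\scrL$ and the cost is zero.

\smallskip
\noindent{\it Step 2: Filling.}

Take $k=\|b\|$ and $\sum a_j=b$. Choose the constant in $\Psi$ so that $\Phi-\Psi$ has mean zero on $A$. By Poincar\'e's inequality, Lemma \ref{L-Glue} applies with $J\le C\mu(A)$; note that $\mu(A)\ge c$ if $b\neq0$. For the same reason, the constant in \eqref{Standard} is at most $C\mu(A)$. The new triangles therefore cost at most $\kappa\|b\|\log r+C\mu(A)$.

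By Lemma \ref{L-Convert}, and since $w\ge0$ in $A$, the old triangles in $\theta B$ cost at least $\mu(B)-C\sqrt{\mu(A)}$. The disc $\theta B$ contains at most $Cr^2$ good points and at most $Cr^2$ new vertices. This proves (a).

\smallskip
\noindent{\it Step 3: Climb.}

Let $\lambda\in\scrL$ with $|\lambda|\le c'_\theta r$, and set $X^*:=X+\lambda$ and $\Phi^*(z):=\Phi(z-\lambda)+\lambda$. With $u=\Phi-\mathrm{id}$ we have $\Phi^*-\Phi=u(\cdot-\lambda)-u$. On the middle third of $A$, its $L^2$ norm is at most $|\lambda|\,\|\grad u\|_{L^2(A)}\le Cr$. We glue there by Lemma \ref{L-Glue}, at cost at most $C$.

To count the vertices, consider a closed edge path $\ell$ winding once around $A$, with base point $z_0$, and set
$$
\cI(\ell):=\frac12\Big(\int_\ell\Phi\wedge d\Phi+\Phi(z_0)\wedge b\Big).
$$
This number does not depend on the base point. By Stokes' formula on the cut annulus, the number of triangles between an inner path $\ell_0$ and an outer path $\ell_1$ is $2(\cI(\ell_1)-\cI(\ell_0))$.

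In the new mesh, the values of the chart are unchanged on $\ell_1$. On the translate of $\ell_0$ they are shifted by $\lambda$, which adds $\lambda\wedge b$ to $\cI(\ell_0)$. So the number of vertices increases by $-\lambda\wedge b$. Choose for $\lambda$ a multiple of a shortest vector $a$ not parallel to $b$. Since $1\le|a\wedge b|\le C$, this proves (b).

\smallskip
\noindent{\it Step 4: Dipole.}

Here $b=0$. Use Step 1 with $k=2$, $a_2=-a_1$, and $z_1-z_2$ parallel to $a_1$. Glue as in Step 2. The cost is at most $2\kappa\log r+C$.

Let $\ell$ be a closed edge path in the outer part of $A$. Before the modification it encloses $2\cI(\ell)$ triangles, since $\theta B\subset\Omega$. After the modification, we apply Stokes' formula with the two cores removed and a slit along an edge path next to the segment $[z_1,z_2]$. The values of $\Phi^*$ on the two sides of the slit differ by $\pm a_1$. If $z_1',z_2'$ are its ends, the number of enclosed triangles is
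$$
2\cI(\ell)\pm2a_1\wedge\big(\Phi^*(z_1')-\Phi^*(z_2')\big)+O(1)=2\cI(\ell)+O(\log r),
$$
because $a_1\wedge(z_1-z_2)=0$ and $|u_{a_j}|\le C\log r$ there. Finally, apply Step 3 to the annulus $\{r/8<|z-z_1|<r/4\}$ of the new configuration to reach the required number of vertices.
\end{proof}

\begin{cor}\label{C-Upper}
Both $R_N$ and $S_N$ are at most $\kappa\log N+C$. Moreover,
$$
R_N\le S_N+C\log(2+S_N).
$$
\end{cor}

\begin{proof}
For a lattice $L\supset\Gamma$ with $n$ points on $\bT$,
\begin{equation}\label{ExcessL}
\cE(L)=(G(L)-q)\frac{N^2}n+q\frac{(N-n)^2}n .
\end{equation}
The measure $\mu$ of $L$ is uniform. If $\cE(L)=o(N)$ and $n\sim N$, all its points are good.

Let $\sqrt Nv_1,\sqrt Nv_2$ be a basis of $\Gamma$, with $v_1\wedge v_2=1$. Rotate the coordinates so that $\{v_1\wedge\lambda:\lambda\in\scrL\}$ is dense in $\bR$. Let $\lambda_j\in\scrL$ be closest to $\sqrt Nv_j$, so that $\lambda_1\wedge\lambda_2=N+O(\sqrt N)$. Adding $\lambda$ to $\lambda_2$ changes this number by $\sqrt Nv_1\wedge\lambda+O(|\lambda|)$. Given $\delta>0$, we can thus arrange that
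$$
|\lambda_1\wedge\lambda_2-N|\le\delta\sqrt N,\qquad|\lambda_j-\sqrt Nv_j|\le C_\delta .
$$
Let $M$ be the linear map sending $\sqrt Nv_j$ to $\lambda_j$, and let $L:=M^{-1}\scrL$. Then $n(L)=\lambda_1\wedge\lambda_2$ and $|M-I|\le C_\delta/\sqrt N$. By \eqref{CGI}, $n(L)(G(L)-q)\le C_\delta$, and hence $\cE(L)\le C_\delta$. This bounds $S_N$.

For a small fixed $\delta$, Proposition \ref{P-Surgery}(c) applies to $L$ with $\theta=2$, $m=N-n(L)$ and $r=c\sqrt N$. With \eqref{Mesh}, this bounds $R_N$.

Now let $L$ realize $S_N$, and let $m:=N-n(L)$. The bound on $S_N$ gives $|m|\le C\sqrt N$. If $|m|\ge\sqrt N/\log N$, then $S_N\ge\kappa\log N-2\kappa\log\log N$, and the last claim follows from the bound on $R_N$. Otherwise, take a disc of radius $r=C(1+|m|)$. By \eqref{ExcessL} we have $\cE(L)\le n(L)(G(L)-q)+C\le C\log N$, so the doubled disc has bounded measure $\mu$. Proposition \ref{P-Surgery}(c) and \eqref{Mesh} give $R_N\le S_N+C$.
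\end{proof}

\section{The number of defects}\label{S5}

In this section $X$ is an optimal quantizer, and we may assume that $Z$ is not empty. We first surround the bad points by discs to which Proposition \ref{P-Surgery} applies.

\begin{lem}\label{L-Discs}
Let $M\ge1$ and $0<\gamma\le\frac1{10}$. There are $\theta\in(1,2]$, $C$ and $s_*$, depending on $M$ and $\gamma$, with the following property. If $s_*\le s\le\frac1{100}\log N$ and $g(2s)\le Ms$, then there are at most $\#Z$ discs $B_i$, with radii in $[e^s,e^{(1+\gamma)s}]$, such that:
\begin{enumerate}
\item the discs $\theta B_i$ are disjoint;
\item each disc of radius $e^s$ centered in $Z$ lies in some $B_i$, and each $B_i$ contains such a disc;
\item the annuli $A_i:=\theta B_i\setminus B_i$ satisfy $\sum_i\mu(A_i)\le1$;
\item the total charge of the $B_i$ is at most $C$, and lies between $p((1+\gamma)s)$ and $p((1-\gamma)s)$.
\end{enumerate}
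\end{lem}

We call such a family a \emph{cover at scale $s$}.

\begin{proof}
By \eqref{Count}, $\#Z\le Ms/\eta$. Set $\theta:=\exp(\gamma\eta/8M)$ and $J:=\lceil2Ms/\eta\rceil$. Start from the discs of radius $e^s$ centered in $Z$. Whenever two closed discs meet, merge them into one disc which contains both and whose radius is at most the sum of theirs. Then repeat $J$ times the following step: multiply all radii by $\theta$, and merge again. For large $s$, the radii never exceed $\#Z\,\theta^Je^s\le e^{(1+\gamma)s}$.

Each merging decreases the number of discs, so at least $Ms/\eta$ steps involve no merging. The annuli swept in different steps are disjoint and lie within distance $e^{2s}$ of $Z$. Hence, in one step without merging, they have total measure at most $\eta\le1$. The discs at the start of this step satisfy (1)--(3).

By Lemma \ref{L-Annulus}, their total charge is at most $C\sum\mu(A_i)\le C$. It is at least $p((1+\gamma)s)$ by the definition of $p$. Finally, a disc of radius at most $e^{(1-\gamma)s}$ which meets $\bT\setminus\Omega$ lies in some $B_i$, by (2). Subadditivity gives the last bound.
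\end{proof}

Let us fill some of the discs of a cover at scale $s$, indexed by a set $I$, using Proposition \ref{P-Surgery}(a). For large $s$, the number of vertices changes by at most $e^{3s}$. Suppose that a further modification brings this number back into $[N-C,N]$, and let $\Xi$ bound its cost plus the last term of \eqref{Mesh}. Since $X$ is optimal, \eqref{Mesh} gives
\begin{equation}\label{Compare}
\sum_{i\in I}\mu(B_i)\le\kappa(1+\gamma)s\sum_{i\in I}\|b_i\|+C\sqrt{\#I}+\Xi .
\end{equation}
Here $b_i$ is the Burgers vector of $A_i$, and we used $\sum_{i\in I}\sqrt{\mu(A_i)}\le\sqrt{\#I}$. Filling all the discs, we obtain in particular
\begin{equation}\label{Upper}
g(s)\le\kappa(1+\gamma)s\,p((1-\gamma)s)+C\sqrt s+\Xi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T-Defects}]
By \eqref{Count}, it is enough to find a scale $t\ge\log D$, bounded independently of $N$, at which $g(t)\le Ct$. We descend from large scales to small ones. Each argument below requires the current scale to exceed a constant; as soon as it does not, the proof is over.

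\smallskip
\noindent{\it Step 1: Descent through neutral scales.}

By Corollary \ref{C-Upper}, there is a constant $M\ge1$ such that $g(t)\le Mt$ for $t=\frac1{100}\log N$.

Assume that $g(t)\le Mt$ for some large $t\le\frac1{100}\log N$, and that $p(t/20)=0$. Take a cover at scale $s=t/10$, with $\gamma=\frac1{10}$. Its total charge is zero. Let $r=Ce^{3s}$. The torus contains at least $cN/r^2$ disjoint discs of radius $4r$, while $\#Z+\mu(\bT)\le C\log N$. One of these discs therefore has no bad point and has measure at most $1$. Its concentric half is far from the cover, and Proposition \ref{P-Surgery}(c) applies there. This gives
$$
\Xi\le2\kappa\log r+C\le s/2 .
$$
By \eqref{Upper}, $g(s)\le s/2+C\sqrt s\le Ms$. So the bound $g(t)\le Mt$ passes from $t$ to $t/10$.

Iterating, either we reach a bounded scale, or we find a large $t_1$ such that
\begin{equation}\label{Charged}
g(t_1)\le20Mt_1,\qquad p(t_1)\ge1 .
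\end{equation}

\smallskip
\noindent{\it Step 2: A reservoir of points.}

By \eqref{Charged} there is a cover at scale $t_1/2$, with $\gamma=\frac1{10}$, and its total charge is at least $p(t_1)\ge1$. So there is an annulus $A$ of fixed ratio, with nonzero Burgers vector and $\mu(A)\le1$. Both its radius and its distance to $Z$ are at least $e^{t_1/2}$.

For $s\le t_1/10$, the discs of a cover at scale $s$ are far from $A$, and $e^{3s}$ is much smaller than the radius of $A$. We can thus restore the number of vertices by applying Proposition \ref{P-Surgery}(b) in $A$. Consequently
\begin{equation}\label{Reservoir}
\hbox{\eqref{Compare} and \eqref{Upper} hold with }\Xi\le C_1\hbox{ for all large }s\le t_1/10,
\end{equation}
where $C_1$ depends only on $M$ and $\eta$.

\smallskip
\noindent{\it Step 3: The charge does not grow.}

Let $t_2:=t_1/10$. By \eqref{Charged} there is a cover at scale $t_2/4$, and Lemma \ref{L-Discs}(4) gives $p(t_2/2)\le P$ for a constant $P$. Set
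$$
M':=\max(200M,\,4\kappa P+2),\qquad\gamma:=\frac1{100(P+1)} .
$$
The inequalities
\begin{equation}\label{Induction}
g(2t)\le M't,\qquad p(t/2)\le P
\end{equation}
hold for $t=t_2$. We show that, if they hold for some large $t\le t_2$, then they hold for $t/2$.

Let $p_0:=p((1-\gamma)t)$, so that $p_0\le P$. By \eqref{Upper} with $s=t$, and by \eqref{Reservoir},
\begin{equation}\label{Up}
g(t)\le\kappa(1+\gamma)p_0t+C\sqrt t .
\end{equation}
For large $t$ this is at most $M't/2$, which is the first inequality of \eqref{Induction} for $t/2$.

Next, take a cover at scale $s=\gamma t$; it exists because $g(2s)\le(M'/\gamma)s$. The number of its discs with nonzero charge is bounded, by Lemma \ref{L-Discs}(4). Let $I$ index the discs with zero charge. Each of them contains a bad cell, so \eqref{Compare} and \eqref{Reservoir} give
$$
\eta\,\#I\le C\sqrt{\#I}+C_1 .
$$
Hence $\#I$ is bounded as well. Therefore $Z$ is covered by a bounded number of discs of radius $e^{2\gamma t}$ centered in $Z$. Moreover $g(t)\le M't\le e^{\gamma t}$, so Corollary \ref{C-Lower} applies between the scales $2\gamma t$ and $t$.

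Suppose that $p(t/4)\ge p_0+1$. Then $p\ge p_0+1$ on $[2\gamma t,t/4]$, and $p\ge p_0$ on $[t/4,(1-\gamma)t]$. Corollary \ref{C-Lower}, with $P+1$ in place of $P$, gives
$$
g(t)\ge\kappa t\big((1-3\gamma)p_0+\tfrac14-2\gamma\big)-C\sqrt t .
$$
Comparing with \eqref{Up}, we find
$$
\tfrac14\le4\gamma P+2\gamma+Ct^{-1/2}\le\tfrac1{25}+Ct^{-1/2},
$$
which is false for large $t$. Thus $p(t/4)\le p_0\le P$, and \eqref{Induction} holds for $t/2$.

\smallskip
\noindent{\it Step 4: Conclusion.}

The constants in Step 3 depend only on $M$, $\eta$ and the shape of $\bT$, and not on the number of iterations. Hence \eqref{Induction} propagates down to a bounded scale $t$, where \eqref{Count} gives $\#Z\le M't/\eta\le C$.

By Lemma \ref{L-Cell}, the cell of a good point is a hexagon within distance $C\sqrt\eta$ of a regular hexagon of unit area centered at that point. We choose $\eta$ in terms of $\delta$. The finitely many small values of $N$ are covered by enlarging the constant.
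\end{proof}

\section{The second term of the optimal error}\label{S6}

We keep $\eta$ fixed. Let $X$ be optimal, so that $\#Z\le C$, and write $R:=2+R_N$. Recall that $R\le C\log N$.

\begin{proof}[Proof of Theorem \ref{T-Remainder}]
In view of Corollary \ref{C-Upper}, it remains to prove that
$$
R_N\ge S_N-C\sqrt R .
$$
Let $s:=2\log R+C$, with $C$ large. Let $t$ be the infimum of the $\tau\in[s,\bar t]$ such that $p(\tau)=0$, with $t:=\bar t$ if there is none.

\smallskip
\noindent{\it Step 1: The energy of the dislocations.}

Since $\#Z\le C$, for each of two generators of $\Gamma$ there is a closed strip in $\bT$, parallel to this generator, whose width and distance to $Z$ are at least $c\sqrt N$. The proof of Lemma \ref{L-Annulus}, applied to these strips, shows that their holonomies are translations.

The complement of the strips is a parallelogram containing $Z$. The holonomy of its boundary is a commutator of translations, hence trivial. So the Burgers vectors of any family of finite charge in the definition of $p$ add up to zero, after rotations by multiples of $\pi/3$. In particular $p$ never equals $1$, and $p\ge2$ on $[s,t)$. Corollary \ref{C-Lower} gives
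\begin{equation}\label{Inner}
g(t)\ge2\kappa(t-s)-C\sqrt R\ge2\kappa t-C\sqrt R .
\end{equation}
If $t>\bar t-1$, this yields $R_N\ge\kappa\log N-C\sqrt{\log N}$, and we conclude by Corollary \ref{C-Upper}. From now on $t\le\bar t-1$, so that $p(t+1)=0$.

\smallskip
\noindent{\it Step 2: The underlying lattice.}

Grow and merge discs as in Lemma \ref{L-Discs}, starting from the radius $e^{t+3}$, with $\theta=2$ and $\#Z+1$ steps. We obtain boundedly many discs $B_i$, of radii at most $Ce^t$, which contain the $e^{t+3}$-neighborhood of $Z$ and have disjoint doubles. By subadditivity their charges are zero.

Hence $\Phi$ is single valued on the preimage in $\bC$ of $\bT\setminus\bigcup B_i$. By Step 1, there is a linear map $M$, with $M\Gamma\subset\scrL$, such that
$$
\Phi(z+v)=\Phi(z)+Mv\qquad\hbox{for }v\in\Gamma .
$$
In each annulus $2B_i\setminus B_i$, use a cutoff to interpolate between $\Phi$ and the isometry given by Lemma \ref{L-Annulus} and Poincar\'e's inequality. Extend the result to $B_i$ by this isometry. We obtain a Lipschitz map $\tilde\Phi$ with the same periods, equal to $\Phi$ on $U:=\bT\setminus\bigcup2B_i$, and such that $\int_\bT\Dist(\grad\tilde\Phi,SO(2))^2\le CR$.

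Apply \eqref{Rigid} on a fundamental parallelogram. Since $M$ is the mean of $\grad\tilde\Phi$, we may assume after a rotation that
\begin{equation}\label{Global}
\int_\bT|\grad\tilde\Phi-I|^2\le CR,\qquad|M-I|^2\le CR/N .
\end{equation}

Let $L:=M^{-1}\scrL$. Then $L\supset\Gamma$ and $n(L)=N\det M=\int_\bT\det\grad\tilde\Phi$. Each Delaunay triangle in $U$ contributes exactly $\frac12$ to this integral, and there are $2N$ triangles in all. Therefore
$$
|N-n(L)|\le\sum_{T\not\subset U}\Big(\big|\tfrac12-|T|\big|+\int_T|1-\det\grad\tilde\Phi|\Big).
$$
These triangles have total area at most $Ce^{2t}$. By Lemma \ref{L-Cell}, at most $CR$ of them have a bad vertex, and the others satisfy $|\frac12-|T||\le C\sqrt{\eps(x)}$ for each vertex $x$. With \eqref{Global} and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{Mismatch}
|N-n(L)|\le Ce^tR .
\end{equation}

\smallskip
\noindent{\it Step 3: The energy of the lattice.}

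Let $\Sigma$ be the gradient of $\cW$ at $M-I$. Then $|\Sigma|\le C\sqrt{R/N}$, and
$$
\Sigma:(M-I)-\cW^*(\Sigma)=\cW(M-I).
$$
By \eqref{Global}, $\int_U(\grad\Phi-I)=N(M-I)+O(e^t\sqrt R)$. Integrating \eqref{Dual} over $U$, we find
$$
\int_UW(\grad\Phi)\ge N\cW(M-I)-Ce^tR/\sqrt N-C\ge N\cW(M-I)-C,
$$
because $e^t\le\sqrt N/\log N$. By \eqref{CGI} and \eqref{Global},
$$
n(L)(G(L)-q)\le N\cW(M-I)+C .
$$
On the other hand, Lemma \ref{L-Convert}, with a cutoff in each annulus $2B_i\setminus B_i$, gives
$$
\int_UW(\grad\Phi)\le\mu\Big(\bT\setminus\bigcup B_i\Big)+C\sqrt R\le R_N-g(t)+C\sqrt R .
$$
Combining these inequalities with \eqref{Inner}, we arrive at
\begin{equation}\label{Final}
R_N\ge n(L)(G(L)-q)+2\kappa t-C\sqrt R .
\end{equation}
By \eqref{Mismatch}, the right hand side is at least $S_N-C\sqrt R$.
\end{proof}

For the hexagonal torus we need two facts about the increasing sequence $(n_j)$ of the norms of nonzero elements of $\bZ[\omega]$, where $\omega=e^{i\pi/3}$. As $Y\to\infty$,
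\begin{equation}\label{Norms}
\#\{j:n_j\le Y\}\le\frac{CY}{\sqrt{\log Y}},\qquad\sum_{n_j\le Y}(n_{j+1}-n_j)^{5/4}\le CY(\log Y)^{1/8}.
\end{equation}
The first is the classical Landau--Bernays estimate; see \cite{Od}. The second is the theorem of Matom\"aki and Radziwi\l\l{} \cite{MR} on gaps between norms from a number field, applied to $\mathbf Q(\omega)$ with the exponent $5/4$.

\begin{proof}[Proof of Theorem \ref{T-Hex}]
The quantities $n(L)$ and $G(L)$ are invariant under similarities, so in computing them we take $\Gamma=\bZ[\omega]$. Fix a small $\delta>0$, and consider $N\in[Y/2,Y]$.

\smallskip
\noindent{\it Step 1: Upper bound.}

For $0\ne\alpha\in\bZ[\omega]$, the lattice $L=\alpha^{-1}\Gamma$ has $G(L)=q$ and $n(L)=|\alpha|^2$. By \eqref{Norms}, the gaps between norms which are longer than $(\log Y)^{1/2+\delta}$ contain at most $CY(\log Y)^{-\delta/4}$ integers up to $Y$. For the other $N$,
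$$
S_N\le(1+2\delta)\kappa\log\log Y+C .
$$

\smallskip
\noindent{\it Step 2: Lower bound.}

Let $L\supset\Gamma$ have $n:=n(L)\in[Y/4,2Y]$ and $n(G(L)-q)\le K:=\log\log Y$. Apply Lemma \ref{L-Cell} to the dilate of $L$ with covolume one, for which $\eps(x)=G(L)-q$. It provides a linear map $z\mapsto\alpha z+\alpha'\bar z$ from $L$ onto $\bZ[\omega]$, with $|\alpha'|^2\le C|\alpha|^2K/n$.

The determinant of this map is $n=|\alpha|^2-|\alpha'|^2$, so that $|\alpha'|^2\le CK$. The images of $1$ and $\omega$ lie in $\bZ[\omega]$, and hence so do $\sqrt{-3}\,\alpha$ and $\sqrt{-3}\,\alpha'$. Thus $3n$ is within $CK$ of a norm.

By \eqref{Norms}, there are at most $CKY/\sqrt{\log Y}$ such integers $n$. Therefore all but $o(Y)$ integers $N\in[Y/2,Y]$ have the following property:
\begin{equation}\label{Far}
n(L)(G(L)-q)\le\log\log Y\quad\Longrightarrow\quad|N-n(L)|\ge(\log Y)^{1/2-\delta}.
\end{equation}
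Since $\kappa<1$, these $N$ satisfy $S_N\ge(1-2\delta)\kappa\log\log Y$.

\smallskip
\noindent{\it Step 3: Conclusion.}

Letting $\delta\to0$ slowly, we obtain a set of density one along which $S_N\sim\kappa\log\log N$ and \eqref{Far} holds with $\delta=o(1)$. By Theorem \ref{T-Remainder}, $R_N\sim\kappa\log\log N$ along this set.

For such $N$ and any optimal quantizer, let $s$, $t$ and $L$ be as in the proof of Theorem \ref{T-Remainder}. The case $t>\bar t-1$ is excluded, since $R_N=o(\log N)$. Inequalities \eqref{Final}, \eqref{Far} and \eqref{Mismatch} give
$$
e^t=(\log N)^{1/2+o(1)} .
$$
In particular $t>s$, and so $p(s)>0$.

If all cells were hexagons, all degrees would be equal to six, because $\sum_xk_x=6N$. The charts could then be continued across $Z$, and every disc would have zero charge. Merging the discs of radius $11D$ around the boundedly many bad points, we would get $p(s)=0$. This contradiction completes the proof.
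\end{proof}

The last step also locates the defects. For almost all $N$, the optimal quantizers of the hexagonal torus contain dislocations, and the least radius of discs that group them into neutral clusters is $(\log N)^{1/2+o(1)}$ lattice spacings.

\end{document}
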